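\documentclass[a4paper,11pt]{amsart}
\usepackage[OT2,T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ques}[theorem]{Question}

\DeclareMathOperator{\Card}{Card}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\tors}{\mathrm{tors}}

\begin{document}

\title{Regulators of abelian varieties and the Brauer--Siegel ratio}
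\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.}
We prove that an abelian variety of dimension $g$ and rank $r$ over a number field of degree $d$ has regulator at least $(21/20)^r h^{-C}$, where $h\geq2$ bounds its stable Faltings height and $C$ depends only on $g$ and $d$. It follows that the Brauer--Siegel ratio of abelian varieties over a number field has non-negative lower limit, with no hypothesis on heights, ranks or $L$-functions. This was known over global function fields.

{\flushleft
\textbf{Keywords:} Abelian varieties, regulators, Brauer--Siegel ratio, determinant method.\\
\textbf{Mathematics Subject Classification:} 11G10, 11G50, 14G05.}

\medskip

\noindent\textbf{R\'esum\'e.}
Nous montrons que le r\'egulateur d'une vari\'et\'e ab\'elienne sur un corps de nombres cro\^it exponentiellement avec le rang, \`a une puissance pr\`es de la hauteur de Faltings stable. La limite inf\'erieure du quotient de Brauer--Siegel est donc positive ou nulle.

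\section{Introduction}

Let $A$ be an abelian variety of dimension $g\geq1$ over a number field $K$. The N\'eron--Tate pairing turns the free part of $A(K)$ into a lattice, whose size is measured by the regulator $\Reg(A/K)$. For the units of a number field, Zimmert \cite{Zim} showed that the regulator grows exponentially with the rank. Hindry \cite{Hin} proposed to pursue the analogy by comparing $\Card\Sha(A/K)\cdot\Reg(A/K)$ with the exponential Faltings height $H(A/K)$, as in the Brauer--Siegel theorem. Any lower bound for this product, and any attempt to deduce an upper bound for $\Sha$ from one for the product, raises the same question: is
$$\Reg(A/K)\geq H(A/K)^{-o(1)}\,?$$
Over global function fields the answer is positive, by Hindry and Pacheco \cite{HiPa}. There the height pairing takes rational values with controlled denominators, see \cite{Ulm}. Number fields offer no such integrality, and to our knowledge the question has remained open for them. We answer it in a stronger form. Write $h_A=\max\{2,h_F(A)\}$, where $h_F$ is the stable Faltings height.

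\begin{theorem}\label{main}
For all $g,d\geq1$ there is a number $C=C(g,d)$ with the following property. If $A$ is an abelian variety of dimension $g$ over a number field $K$ of degree $d$, and $r$ is the rank of $A(K)$, then
$$\Reg(A/K)\geq\Big(\frac{21}{20}\Big)^{r}\,h_A^{-C}.$$
\end{theorem}

The regulator is normalized as in the conjecture of Birch and Swinnerton-Dyer. Since $h_A\leq\max\{2,\log H(A/K)\}$, we obtain the announced inequality.

\begin{corollary}\label{BS}
For every $\varepsilon>0$ one has $\Reg(A/K)\gg_{g,d,\varepsilon}H(A/K)^{-\varepsilon}$. In particular, in any family of abelian varieties of fixed dimension over number fields of fixed degree, with finite Tate--Shafarevich groups and with $H(A/K)\to\infty$,
$$\liminf\frac{\log\big(\Card\Sha(A/K)\cdot\Reg(A/K)\big)}{\log H(A/K)}\geq0.$$
\end{corollary}

\begin{rem}
Theorem \ref{main} also gives $r\leq21\,(\log\Reg(A/K)+C\log h_A)$. Moreover, any upper bound for $\Card\Sha\cdot\Reg$, such as the conditional ones of \cite{Hin,Sur}, now yields the same bound for $\Card\Sha$ up to a factor $h_A^C$, whatever the rank.
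\end{rem}

Earlier unconditional bounds are useful when the rank is bounded. Minkowski's theorem and the height estimates of Masser, David, or Bosser and Gaudron \cite{BoGa} give $\Reg(A/K)\geq(rh_A)^{-Cr}$; this is the route taken in \cite{Sur}. Autissier, Hindry and Pazuki \cite{AHP} derived regulator bounds from counts of small points through van der Corput's theorem. For elliptic curves of fixed rank $r\geq4$ their bound tends to infinity with the height, which ours does not, but it contains a factor $r^{-r}$. Bounds conditional on the Lang--Silverman conjecture are given in \cite{Hin,Paz16}. In general the rank is only known to be $O_{g,K}(\log H(A/K))$, see \cite{Paz16}. So even a factor $c^r$ with $c<1$ could cost a power of $H(A/K)$. What matters in Theorem \ref{main} is that $21/20$ exceeds $1$, in every dimension.

As in \cite{AHP}, we bound the regulator by counting points. We count up to a height proportional to $r$, where the number of points is exponential and the exponent is decisive; Loher and Masser \cite{LoMa} made such a count for the multiplicative group. Our tool is the $p$-adic determinant method of Heath-Brown \cite{HB} and Salberger \cite{Sal}, which goes back to Bombieri and Pila. Applying it one dimension at a time produces an exponent that grows with $g$. Three arguments keep the exponent small enough. First, subvarieties of a simple abelian variety have large degree. Second, a single determinant takes account of a whole chain of subvarieties, each with its own primes. Third, a subvariety of small dimension contains few points of a ball, because sums of these points are almost all distinct.

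Section \ref{def} fixes notation. Section \ref{general} reduces Theorem \ref{main} to a bound for a theta series. Section \ref{degrees} estimates the degrees of subvarieties, and Section \ref{points} develops the determinant method. The proof is completed in Section \ref{simple}, and Section \ref{questions} lists some open questions.

\section{Definitions}\label{def}

The letter $c$ denotes positive numbers that may change from line to line. They depend only on $g$, and on $N$ when a space $\PP^N$ is given. An abelian variety over $\Q$ is \emph{simple} if it has no non-zero proper abelian subvariety defined over $\Q$.

\subsection{Heights}
We write $h(x)$ for the absolute logarithmic Weil height on $\PP^N(\Qb)$, and represent rational points by primitive integer vectors. If $h_F(A/K)\geq h_F(A)$ is the Faltings height over $K$, then $H(A/K)=\exp([K:\Q]h_F(A/K))$. The stable height is additive on products, is at least $-c$, and changes by at most $\frac12\log\deg f$ under an isogeny $f$. We use two further results.

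\begin{theorem}[Gaudron--R\'emond \cite{GaRe}]\label{GR}
An abelian variety $A$ of dimension $g$ over $\Q$ has a polarization over $\Q$ of degree at most $h_A^c$, and $\Card A(\Q)_\tors\leq h_A^c$. Every abelian variety isogenous to $A$ over $\Q$ is linked to it by an isogeny of degree at most $h_A^c$.
\end{theorem}

\begin{theorem}[{\cite[Proposition 3.9]{DaPh} and \cite{Paz12}}]\label{theta}
Let $A$ be an abelian variety of dimension $g$ over $\Qb$, principally polarized by a symmetric line bundle $L_0$. The theta embedding $\Theta$ defined by $L_0^{16}$ satisfies $h(\Theta(x))\leq\hh_{L_0^{16}}(x)+c\,h_A$ for all $x\in A(\Qb)$.
\end{theorem}

\subsection{Regulators}
Let $\check A$ be the dual of $A$, and $\langle\cdot,\cdot\rangle$ the N\'eron--Tate pairing on $A(K)\times\check A(K)$ defined by the Poincar\'e bundle. Here heights are relative to $K$, that is, not divided by $[K:\Q]$. Then $\Reg(A/K)$ is the absolute value of the determinant of this pairing on bases modulo torsion. It equals $1$ if $r=0$.

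Suppose $K=\Q$ and let $\varphi:A\to\check A$ be a polarization. Put
$$\lambda_\varphi=(\deg\varphi)^{1/2g},\qquad \hh_\varphi(P)=\frac{|\langle P,\varphi P\rangle|}{2\lambda_\varphi}.$$
If a symmetric line bundle $L$ induces $\varphi$, then $(L^g)=g!\,\lambda_\varphi^g$ and $\hh_L=\lambda_\varphi\hh_\varphi$. Let $\Reg_\varphi(A)$ be the Gram determinant of $\hh_\varphi(P+P')-\hh_\varphi(P)-\hh_\varphi(P')$ on $A(\Q)$ modulo torsion. If $u_\varphi$ is the index of $\varphi A(\Q)$ in $\check A(\Q)$ modulo torsion, then
\begin{equation}\label{regphi}
\Reg_\varphi(A)=\lambda_\varphi^{-r}u_\varphi\Reg(A/\Q).
\end{equation}

\subsection{Subvarieties}
Varieties are geometrically irreducible. The degree of a closed subset of $\PP^N$ is the sum of the degrees of its irreducible components, so that $\deg(Z\cap Z')\leq\deg Z\deg Z'$ by B\'ezout's inequality. Let $R_n(Y)$ be the space of restrictions to a variety $Y$ of complex forms of degree $n$. If $\dim Y=k$ and $n\geq D\geq\deg Y$, then
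\begin{equation}\label{hilbert}
\frac{\deg Y}{k!}(n-D)^k\leq\dim R_n(Y)\leq\frac{\deg Y}{k!}(n+k)^k.
\end{equation}
The upper bound is due to Chardin \cite{Cha}. The lower one follows by projecting $Y$ birationally onto a hypersurface of the same degree. Recall also that the forms of degree $D$ vanishing on $Y$ define $Y$ as a set, and as a scheme at its smooth points \cite{Mum}.

\section{Lower bounds for regulators}\label{general}

\subsection{Poisson and regulators}
Let $A$ be an abelian variety over $\Q$ of rank $r\geq1$, with a polarization $\varphi$. For $\beta>0$ put
$$\theta(\beta)=\sum_{P\in A(\Q)}e^{-\beta\hh_\varphi(P)}.$$
The following facts are standard in the geometry of numbers, see \cite{Ban}. The first one plays the role of \cite[Lemma 3.4]{AHP}.

\begin{lemma}\label{poisson}
\begin{itemize}
\item[(a)] One has $\theta(\beta)\geq\Card A(\Q)_\tors\cdot(2\pi/\beta)^{r/2}\Reg_\varphi(A)^{-1/2}$.
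\item[(b)] For $z\in A(\Q)\otimes\R$, $T\geq0$ and $j\geq1$, at most $j^{r/2}e^{\beta T}\theta(\beta)$ points $P\in A(\Q)$ satisfy $\hh_\varphi(P-z)\leq jT$.
\item[(c)] If $\beta\geq1$, the points with $\hh_\varphi(P)\leq r$ contribute at least $\theta(\beta)/2$ to $\theta(\beta)$.
\end{itemize}
\end{lemma}

\begin{proof}
For the norm $\|P\|^2=2\hh_\varphi(P)$, Poisson's formula reads
$$\sum_Pe^{-\beta\hh_\varphi(P-z)}=\frac{\Card A(\Q)_\tors}{\Reg_\varphi(A)^{1/2}}\Big(\frac{2\pi}{\beta}\Big)^{r/2}\sum_ye^{-2\pi^2\|y\|^2/\beta}e^{2\pi i\,y(z)},$$
where $y$ runs through the dual lattice. This gives (a). It also shows that the sum is largest for $z=0$, and that $\beta^{r/2}\theta(\beta)$ is non-decreasing. So the count in (b) is at most $e^{\beta T}\theta(\beta/j)\leq e^{\beta T}j^{r/2}\theta(\beta)$. Finally, the weighted mean of $\hh_\varphi$ is $-\theta'/\theta\leq r/2\beta$, and (c) follows from Markov's inequality.
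\end{proof}

\subsection{Reduction to simple abelian varieties}
Sections \ref{degrees} to \ref{simple} are devoted to the following estimate.

\begin{theorem}\label{thetabound}
If $A$ is simple over $\Q$, of dimension $g$ and rank $r\geq1$, then
$$\theta(5.33)\leq\Card A(\Q)_\tors\cdot32^{r/62}\,(r\,h_A\deg\varphi)^c.$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}, given Theorem \ref{thetabound}]
Weil restriction to $\Q$ preserves the rank and the regulator \cite{Mil72}, and multiplies the dimension and the stable height by $d$. So we may assume $K=\Q$.

Suppose first that $A$ is simple, with $r\geq1$. Take $\varphi$ as in Theorem \ref{GR}, and let $\chi=(\deg\varphi)^{1/2}$. Then $\check\varphi=\chi\varphi^{-1}$ is a polarization of $\check A$, with $\lambda_\varphi\lambda_{\check\varphi}=\chi$ and $u_\varphi u_{\check\varphi}=\chi^r$. By \eqref{regphi},
$$\Reg(A/\Q)^2=\Reg_\varphi(A)\Reg_{\check\varphi}(\check A).$$
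Since $2\pi/(5.33\cdot32^{1/31})>1.054$, Lemma \ref{poisson}(a) and Theorem \ref{thetabound} show that each factor is at least $1.054^r(rh_A)^{-c}$. This is at least $1.05^rh_A^{-c}$ for a larger $c$.

Otherwise, take an exact sequence $0\to B\to A\to B'\to0$ of non-zero abelian varieties over $\Q$. As $A$ is isogenous to $B\times B'$, Theorem \ref{GR} shows that $B$, $B'$ and their duals have stable height at most $c\,h_A$. Write $\Lambda(\cdot)$ for the rational points modulo torsion, and put
$$\Lambda_1=\ker(\Lambda(A)\to\Lambda(B')),\qquad\Lambda_2=\ker(\Lambda(\check A)\to\Lambda(\check B)).$$
These groups are orthogonal. So $\Reg(A/\Q)$ is the product of the determinants of the pairings on $\Lambda_1\times(\Lambda(\check A)/\Lambda_2)$ and on $(\Lambda(A)/\Lambda_1)\times\Lambda_2$. The two quotients embed in $\Lambda(\check B)$ and $\Lambda(B')$. Moreover $[\Lambda_1:\Lambda(B)]\leq\Card B'(\Q)_\tors$ and $[\Lambda_2:\Lambda(\check B')]\leq\Card\check B(\Q)_\tors$. By Theorem \ref{GR},
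$$\Reg(A/\Q)\geq h_A^{-c}\Reg(B/\Q)\Reg(B'/\Q),$$
and we conclude by induction on $g$.
\end{proof}

\section{Degrees of subvarieties}\label{degrees}

In this section $A$ is simple over $\Q$, of dimension $g$. Call a subvariety of $A_\C$ \emph{admissible} if it is defined over a finitely generated subfield of $\C$ in which $\Q$ is algebraically closed. The next lemma is a variant of a classical result of Barth, see \cite[Chapter VIII]{Deb}.

\begin{lemma}\label{kneser}
If $Z$ is admissible and $Y$ is a subvariety defined over $\Q$, then $Z+Y$ is admissible and $\dim(Z+Y)=\min\{g,\dim Z+\dim Y\}$.
\end{lemma}

\begin{proof}
The variety $V=Z+Y$ is defined over any field of definition of $Z$. Suppose $\dim V<\dim Z+\dim Y$. For each smooth point $v$ of $V$, the set $Z\cap(v-Y)$ has a component $F$ of positive dimension. For $a\in F$ we have $Z+v-a\subset V$, hence $T_aF\subset T_vV$ inside $\Lie A$. So $T_vV$ contains the Lie algebra of the abelian subvariety generated by $F-F$. There are only countably many abelian subvarieties. Hence one of them, non-zero, is tangent to $V$ at every smooth point, and it stabilizes $V$. The neutral component of the stabilizer of $V$ is defined over the field of definition of $Z$. It is also defined over $\Qb$, like every abelian subvariety. It is thus defined over $\Q$, and $V=A$.
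\end{proof}

For $0<x\leq1$ we put $w(x)=\exp(1-x+x\log x)$. This function decreases from $e$ to $1$.

\begin{proposition}\label{volume}
Let $L$ be ample on $A$, with $(L^g)=g!\,\lambda^g$. Every subvariety $Y$ of dimension $k\geq1$ defined over $\Q$ satisfies
$$\big((L^k\cdot Y)/k!\big)^{1/k}\geq\lambda\,w(k/g).$$
\end{proposition}

\begin{proof}
Let $\Omega\simeq\mathrm{SL}_g(\C)/\mathrm{SU}(g)$ be the space of invariant K\"ahler forms on $A(\C)$ of total volume $1$. For $\omega\in\Omega$, let $v(Z)$ be the volume of a subvariety $Z$. We must show that $v(Y)\geq w(k/g)^k$ for $\omega_0=c_1(L)/\lambda$.

Let $Z$ be admissible of dimension $z<g$. We define an admissible variety $Z^+$ as follows.

If $z+k\leq g$, put $Z^+=Z+Y$, which has dimension $z+k$. Let $\alpha_a$ be the pull-back of $\omega$ by the orthogonal projection onto $(T_aZ)^\perp$. Computing the Jacobian of the sum map gives
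\begin{equation}\label{sum}
v(Z^+)\leq\int_Z\Big(\int_Y\frac{\alpha_a^k}{k!}\Big)\,d\mathrm{vol}(a)\leq v(Z)v(Y).
\end{equation}

If $z+k>g$, then $Z-Y=A$. Let $(a,b)$ be a generic point of $Z\times Y$ over a field $F$ witnessing that $Z$ is admissible. Let $Z^+$ be the component through $a$ of $Z\cap(Y+a-b)$. It has dimension $z+k-g$. It is admissible, being defined over the algebraic closure of $F(a-b)$ in $F(a,b)$. The volume of $Z\cap(Y+t)$ is constant for general $t$. Its mean over $t\in A(\C)$ is at most $v(Z)v(Y)$, by the coarea formula and Hadamard's inequality. So again $v(Z^+)\leq v(Z)v(Y)$.

Start from $Z=\{0\}$ and iterate. With $s=\gcd(g,k)$, we reach $A$ after $g/s$ steps, and the dimension $z$ takes each of the values $0,s,\dots,g-s$ once. Hence $1\leq v(Y)^{g/s}$, for every $\omega\in\Omega$.

We now improve \eqref{sum} by a good choice of $\omega$. Given $\varepsilon>0$, the function $\log v(Y)+\varepsilon\,\mathrm{dist}(\omega,\omega_0)$ attains a minimum on $\Omega$, since $\log v(Y)\geq0$. At this point $\omega$, the volume $v(Y)$ is no larger than at $\omega_0$, and the gradient of $\log v(Y)$ has norm at most $\varepsilon$. Let $\alpha$ be the pull-back of $\omega$ by an orthogonal projection of rank $g-z$. Differentiating along the path $e^{-t(1-z/g)}(e^t\alpha+\omega-\alpha)$ in $\Omega$ gives
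$$\int_Y\alpha\wedge\omega^{k-1}\leq(1-z/g+c\varepsilon)\int_Y\omega^k.$$
We apply the Khovanskii--Teissier inequality for nef classes \cite[Section 5]{Dem} on a resolution of $Y$. It yields $\int_Y\alpha^k\leq(1-z/g+c\varepsilon)^k\int_Y\omega^k$. So \eqref{sum} holds with this extra factor. Repeat the iteration and let $\varepsilon\to0$. For $\omega_0$ we find
$$\frac1k\log v(Y)\geq-\frac sg\sum_{\substack{0\leq z\leq g-k\\ s\mid z}}\log\Big(1-\frac zg\Big)\geq-\int_0^{1-k/g}\log(1-u)\,du=\log w(k/g).\qedhere$$
\end{proof}

\section{Points of bounded height}\label{points}

\subsection{Three lemmas}
The first lemma is an effective Brunn--Minkowski inequality for linear systems. We use Okounkov's valuations, as in \cite{KaKh}.

\begin{lemma}\label{BM}
Let $0<\varepsilon<1$, and let $Y\subset\PP^N$ be a variety of dimension $k\geq1$ and degree at most $D$. Let $W\subset R_n(Y)$ be a non-zero subspace. If $n'\geq c(\varepsilon,k)D^2$, then
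$$\big(\dim W\!\cdot\!R_{n'}(Y)\big)^{1/k}\geq(\dim W)^{1/k}+(1-\varepsilon)(\deg Y/k!)^{1/k}\,n'.$$
\end{lemma}

\begin{proof}
Choose a smooth point of $Y$, and linear forms $z_0,\dots,z_k$ such that the $z_i/z_0$ are local coordinates there. For a non-zero $F\in R_m(Y)$, let $\nu(F)\in\mathbb N^k$ be the exponent of the lowest term of $F/z_0^m$ in the graded lexicographic order. Then $\nu$ is additive, and takes $\dim W$ values on $W\setminus\{0\}$. Also $|\nu(F)|_1\leq mD$ by B\'ezout. The sets $\Gamma_m=\nu(R_m(Y)\setminus\{0\})$ satisfy $\Gamma_m+\Gamma_{m'}\subset\Gamma_{m+m'}$, and $\Gamma_1$ contains $0$ and the unit vectors.

Put $n_0=\lceil3(D+k)/\varepsilon\rceil$ and $n_1=(k+1)(n_0+k)D+k$. Assume $n'\geq3n_1/\varepsilon$, and put $s=(n'-n_1)/(n_0+k)$. The convex hull $\mathcal P$ of $\Gamma_{n_0+k}$ contains $\Gamma_{n_0}+[0,1]^k$. So its volume is at least $\dim R_{n_0}(Y)$, and \eqref{hilbert} gives
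$$s\,\mathrm{vol}(\mathcal P)^{1/k}\geq(1-\varepsilon)(\deg Y/k!)^{1/k}n'.$$
By Carath\'eodory's theorem, a point of $s\mathcal P$ is a non-negative combination of $k+1$ elements of $\Gamma_{n_0+k}$, with coefficients adding up to $s$. Round these coefficients down. The remainder is a non-negative vector of $\ell^1$-norm at most $n_1-k$. It follows that $s\mathcal P+[0,1)^k\subset\Gamma_{n'}+[0,1)^k$. Hence $\nu(W\!\cdot\!R_{n'}(Y))+[0,1)^k$ contains $(\nu(W)+[0,1)^k)+s\mathcal P$, and the Brunn--Minkowski inequality concludes.
\end{proof}

Let $Y\subset\PP^N$ be a variety of dimension $k$ over $\Q$. We say that $x\in Y(\Q)$ is \emph{$p$-regular on $Y$} if there are $N-k$ integer forms vanishing on $Y$ whose gradients at $x$ are independent modulo $p$. This depends only on the reduction of $x$ in $\PP^N(\mathbb F_p)$. The second lemma is the basic estimate of \cite{HB}.

\begin{lemma}\label{padic}
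Suppose $k\geq1$. Let $x_1,\dots,x_\rho$ be $p$-regular on $Y$, with the same reduction modulo $p$. If $F_1,\dots,F_\rho$ are integer forms of the same degree, then
$$\ord_p\det(F_i(x_j))\geq\frac ke\,\rho^{1+1/k}-k\rho.$$
\end{lemma}

\begin{proof}
Dehomogenize at a coordinate which is a $p$-adic unit. By the implicit function theorem, the $F_i$ become power series over $\mathbb Z_p$ in $k$ variables, evaluated at points of $(p\mathbb Z_p)^k$. Expanding the determinant, its valuation is at least the sum of the $\rho$ smallest degrees of monomials in $k$ variables. The $i$-th of these degrees is at least $(k!\,i)^{1/k}-k$. Now use $\sum_{i\leq\rho}i^{1/k}\geq\frac k{k+1}\rho^{1+1/k}$ and $(k!)^{1/k}\geq(k+1)/e$.
\end{proof}

Given $S\subset\PP^N(\Q)$ and an integer $D\geq2$, call a variety $Y$ of degree at most $D$ \emph{anchored} if every form of degree $D$ vanishing on $S\cap Y$ vanishes on $Y$.

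\begin{lemma}\label{badprimes}
Suppose that the points of $S$ have height at most $H$, with $H\geq1$. An anchored variety $Y$ is defined over $\Q$. A smooth point $x\in S$ of $Y$ is $p$-regular for all but at most $D^cH$ primes $p$.
\end{lemma}

\begin{proof}
The forms of degree $D$ vanishing on $Y$ are the solutions of a system of linear equations in at most $D^c$ unknowns, with integer coefficients bounded by $e^{DH}$. So they define $Y$ over $\Q$. By Cramer's rule they have a basis of integer forms with coefficients bounded by $\exp(D^cH)$. Some Jacobian minor of size $N-\dim Y$ of these forms at $x$ is a non-zero integer bounded by $\exp(D^cH)$. Only its prime factors must be excluded.
\end{proof}

\subsection{Chains of subvarieties}
We come to the main counting result. Comparing the subvarieties attached to neighbouring square-free moduli, as we do in its proof, is a device found in Salberger's work \cite{Sal}.

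\begin{theorem}\label{cover}
Let $A$ be simple over $\Q$, of dimension $g$, and embedded over $\Q$ in $\PP^N$ with degree $\Delta=g!\,\lambda^g$. Let $T\geq1$ and $Q=\Delta+T$. Let $S\subset A(\Q)$ be a non-empty set of points of height at most $\lambda T$. Then there are an integer $D\leq Q^c$, a subvariety $Y\subset A$ over $\Q$ with $\dim Y\leq g/32$ and $\deg Y\leq D$, and a subset $U\subset S\cap Y$ such that:
\begin{itemize}
\item[(i)] $\Card S\leq Q^c\,e^{5.15\,T}\Card U$;
\item[(ii)] every closed subset $Z\subsetneq Y$ of degree at most $gD^2$ contains at most $\Card U/1000$ points of $U$.
\end{itemize}
\end{theorem}

\begin{proof}
Note that $1\leq\lambda\leq Q$. We choose in turn a small $\varepsilon$ with $1/\varepsilon$ integral, a large integer $M$, a small $\eta\leq1/1000$ and a small $\delta$. Each depends only on $g$, $N$ and the preceding ones. Constants implied by $O(\cdot)$, and the constant $c_0$ below, depend only on $g$.

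Let $D_0=\lceil Q\rceil^{c}$ with $c$ large, $D_{s+1}=D_s^{M+6}$, and $s_0=\lceil g(M+1)/\delta\rceil$. Put
$$t=400\,T/M+c_1\log Q.$$
Here the constant $c_1$ is so large that the bound of Lemma \ref{badprimes}, for $D=D_{s_0}$ and $H=\lambda T$, is at most $\delta$ times the number of primes in $(e^t,2e^t]$. Choose $X\in S$ and primes $p_1,\dots,p_M$ in this interval, uniformly and independently.

\medskip
\emph{Step 1: subvarieties attached to residue classes.}
For $I\subset\{1,\dots,M\}$, let $\xi_I$ be the list of the pairs $(p_i,X\bmod p_i)$ with $i\in I$. A \emph{$D$-family for $I$} is a random subvariety $Y\subset A_{\Qb}$ with three properties. It contains $X$. It is a function of $X$ and $(p_i)_{i\in I}$. For each value of $\xi_I$, the degrees of the distinct values of $Y$ add up to at most $D$. The constant $A$ is an example when $D\geq\Delta$.

By symmetry, the least expected dimension of a $D$-family depends only on $D$ and $l=\Card I$. Call it $\kappa_l(D)$. It lies in $[0,g]$ and is non-increasing in $l$ and in $D$. So there is some $D=D_s$, with $s<s_0$, such that $\kappa_l(D)-\kappa_l(D^{M+6})\leq\delta$ for all $l$. Fix this $D$ and write $\kappa_l=\kappa_l(D)$. For each $I$ fix a minimizing $D$-family $Y_I$, and write $Y_l=Y_{\{1,\dots,l\}}$ for $0\leq l\leq M$. We have the following principle.

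\begin{itemize}
\item[$(*)$] Let $Z\subsetneq Y_I$ be a random closed subset, possibly empty, which is a function of $X$ and $(p_i)_{i\in I}$. Suppose that, for each value of $\xi_I$, the degrees of its distinct values add up to at most $D^{M+5}$. Then $\Prob(X\in Z)\leq\delta$.
\end{itemize}

Indeed, whenever $X\in Z$ we may replace $Y_I$ by a component of $Z$ through $X$. This gives a $D^{M+6}$-family, and lowers the expected dimension by at least $\Prob(X\in Z)$.

For given primes, a \emph{cell of level $l$} is the set $u$ of all points of $S$ with given reductions modulo $p_1,\dots,p_l$ and given values of $Y_0,\dots,Y_l$. We write $Y_u$ for the value of $Y_l$ on $u$. The cells form nested partitions of $S$. Call $u$ \emph{diffuse} if every closed subset $Z\subsetneq Y_u$ of degree at most $D^4$ contains at most $\eta\Card u$ points of $u$. From $(*)$ we deduce:

\begin{itemize}
\item[(a)] If $I'\subset I$, then $\Prob(Y_I\not\subset Y_{I'})\leq\delta$. Take $Z=Y_I\cap Y_{I'}$ on this event, and $Z=\emptyset$ otherwise.
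\item[(b)] With probability at least $1-\delta$, the variety $Y_I$ is anchored and smooth at $X$. Otherwise $X$ lies in a proper hypersurface section of degree at most $(N+1)D\deg Y_I$, which depends only on the value of $Y_I$.
\item[(c)] The cell of level $l$ containing $X$ is diffuse with probability at least $1-\delta/\eta$. Take for $Z$ a witness in each cell that is not diffuse. There are at most $D^{M+1}$ cells for each value of $\xi_{\{1,\dots,l\}}$.
\end{itemize}

\medskip
\emph{Step 2: a homogeneous subset.}
For $l\geq1$, let $J_l$ be the set of $j\leq l$ such that $Y_l$ is defined over $\Q$ and $X$ is $p_j$-regular on it. Let $j\leq l$ and $I=\{1,\dots,l\}\setminus\{j\}$. The prime $p_j$ is independent of $(X,Y_I)$. By (b) and Lemma \ref{badprimes}, the point $X$ is therefore $p_j$-regular on $Y_I$ with probability at least $1-2\delta$. Comparing expected dimensions and using (a), we have $\Prob(Y_l\neq Y_I)\leq\kappa_{l-1}-\kappa_l+(g+1)\delta$. Therefore
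$$\Prob(j\notin J_l)\leq\pi_l:=\kappa_{l-1}-\kappa_l+(g+3)\delta,\qquad\sum_{l=1}^M\pi_l\leq2g.$$
Call the level $l$ \emph{good} if $l\in J_l$ and $\Card J_l\geq l-\sqrt M$. By Markov's inequality, it fails to be good with probability at most $(1+\sqrt M)\pi_l$. Hence, with probability at least $1/3$, all of the following hold:
\begin{itemize}
\item the primes are distinct;
\item all but at most $8g\sqrt M$ of the levels $1,\dots,M$ are good;
\item $Y_0\supset\dots\supset Y_M$, and these varieties are anchored;
\item all cells containing $X$ are diffuse.
\end{itemize}
Fix primes for which at least a third of the points of $S$ have these properties. The number of possibilities for the dimensions $k_l=\dim Y_l$ and the sets $J_l$ is bounded in terms of $g$ and $M$. For $\eta$ small enough, these data are therefore constant on a set $B$ of such points with $\Card B\geq(M+2)\eta\Card S$.

As long as some cell $u$ has $0<\Card(B\cap u)\leq\eta\Card u$, delete $B\cap u$ from $B$. At most $(M+1)\eta\Card S$ points are deleted, so that finally $\Card B\geq\eta\Card S$. Call a cell \emph{live} if it still meets $B$. If $u$ is live, then $B\cap u$ lies in no closed subset $Z\subsetneq Y_u$ of degree at most $D^4$.

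Let $\tau$ be the first level with $k_\tau\leq g/32$, or $\tau=M+1$ if there is none. Let $\mathcal L$ be the set of good levels $l$ with $1\leq l<\tau$. Put $x_l=k_l/g$ and $G(x)=x^2w(x)$.

\medskip
\emph{Step 3: the determinant.}
We claim that for every $i\in\mathcal L$,
\begin{equation}\label{chain}
tg\Big((i-\sqrt M)\,G(x_i)+\sum_{l\in\mathcal L,\ l>i}G(x_l)\Big)\leq(1+O(\varepsilon))\,eT\,x_i.
\end{equation}
Let $n'$ be a large constant multiple of $D^2$, so that Lemma \ref{BM} applies, and let $n=n'/\varepsilon$. We have $n\leq D^3$ by the choice of $D_0$. Take a live cell $u_0$ of level $i$. Put $V=Y_{u_0}$, $m=k_i$ and $\mathcal N=\dim R_n(V)$.

We select points by a recursive procedure. To \emph{treat} a live cell $u$ of level $l$, with $i\leq l<\tau$, repeat the following as long as possible.
\begin{quote}
Take a form of degree $n$ which vanishes at all points selected so far, but not on $Y_u$. By Step 2, it is non-zero at some $x\in B\cap u$. If $l=\tau-1$, select $x$. Otherwise, treat the cell of level $l+1$ containing $x$.
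\end{quote}
Start with no points, and treat $u_0$. Each selected point imposes a new linear condition on $R_n(V)$. So the procedure stops, after selecting $\mathcal N$ points. Evaluate at these points $\mathcal N$ monomials forming a basis of $R_n(V)$. The determinant $\mathcal D$ is a non-zero integer, and
\begin{equation}\label{upper}
\log|\mathcal D|\leq\mathcal N(n\lambda T+\log\mathcal N)\leq(1+\varepsilon)\,n\mathcal N\lambda T.
\end{equation}

Fix a level $l$ with $i\leq l<\tau$, and write $k=k_l$. Let $u_1,u_2,\dots$ be the cells of level $l$ in the order in which they are treated. When the treatment of $u_s$ begins, the forms of degree $n$ vanishing at the selected points are exactly those vanishing on $Y_{u_1}\cup\dots\cup Y_{u_{s-1}}$. Let $W_s\subset R_n(Y_{u_s})$ be the space of their restrictions. Then $\rho_s=\dim W_s\geq1$ points are selected in $u_s$, and $\sum\rho_s=\mathcal N$.

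Now filter $R_{n+n'}(V)$ by vanishing on the same unions. The $s$-th graded piece contains $W_s\!\cdot\!R_{n'}(Y_{u_s})$. With $a=(1-\varepsilon)\lambda w(x_l)$, Lemma \ref{BM}, Proposition \ref{volume} and \eqref{hilbert} give
$$\mathcal N+kan'\sum_s\rho_s^{1-1/k}\leq\sum_s\big(\rho_s^{1/k}+an'\big)^k\leq\dim R_{n+n'}(V)\leq\big(1+m\varepsilon+O(\varepsilon^2)\big)\mathcal N.$$
By the Cauchy--Schwarz inequality $\mathcal N^2\leq\sum\rho_s^{1-1/k}\sum\rho_s^{1+1/k}$. Therefore
$$\sum_s\rho_s^{1+1/k}\geq(1-O(\varepsilon))\,\frac km\,\lambda w(x_l)\,n\mathcal N.$$

Let $j\in J_l$. The points of each $u_s$ are congruent modulo $p_j$, and $p_j$-regular on $Y_{u_s}$. Expand $\mathcal D$ by Laplace's rule along these groups of points and apply Lemma \ref{padic}. Since $n\geq1/\varepsilon$, we get
$$\ord_{p_j}\mathcal D\geq\frac ke\sum_s\rho_s^{1+1/k}-k\mathcal N\geq(1-O(\varepsilon))\,\frac{g\,G(x_l)}{e\,x_i}\,\lambda n\mathcal N.$$
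We use this with $l=i$ for all $j\in J_i$, and with $j=l$ for all $l\in\mathcal L$ greater than $i$. These primes are distinct and exceed $e^t$. Comparison with \eqref{upper} proves \eqref{chain}.

\medskip
\emph{Step 4: optimization.}
We have $G'(x)=xw(x)(2+x\log x)$ and
$$G''(x)=w(x)\big((1+x\log x)(2+x\log x)+x+x\log x\big)>0,$$
because $x\log x\geq-1/e$. So $G$ is convex and increasing, with $G(0)=0$ and $G(x)\leq x$ on $[0,1]$. Put
$$\Phi(y)=tg\sum_{l\in\mathcal L}G(\min\{x_l,y\}),\qquad E=(1+O(\varepsilon))eT+tg\sqrt M.$$
By \eqref{chain}, we have $\Phi(y)\leq Ey$ whenever $y=x_i$ with $i\in\mathcal L$, and also for $y=0$. The function $\Phi$ is convex between consecutive such values, and constant after the last one. So $\Phi(y)\leq Ey$ on all of $[0,1]$.

Let $y_0=1/32$. Define $\psi(y)=y_0/G(y_0)$ for $y<y_0$, and $\psi(y)=1/G'(y)$ for $y_0\leq y\leq1$. By convexity, $\psi$ is non-increasing. Also $\int_0^xG'\psi=x$ for every $x\geq y_0$. Integration by parts gives
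$$t\sum_{l\in\mathcal L}k_l=\int_0^1\Phi'\psi\leq E\int_0^1\psi.$$
Here
$$\int_0^1\psi=\frac1{w(1/32)}+\int_{1/32}^1\frac1{w(y)(2+y\log y)}\,\frac{dy}y.$$
The first term is less than $0.423$. On the five intervals $[2^{-j-1},2^{-j}]$, $j=0,\dots,4$, bound each of the factors $w(y)$ and $2+y\log y$ by its minimum. The fraction under the integral is then at most
$$0.605,\quad0.526,\quad0.405,\quad0.311,\quad0.255$$
respectively. Hence $\int_0^1\psi\leq0.423+2.102\log2<1.89$.

Since $1.89\,e<5.138$, we may fix $\varepsilon$ so that, after adding the levels outside $\mathcal L$,
$$t\sum_{0\leq l<\tau}k_l\leq5.14\,T+c_0\,t\sqrt M.$$
Fix $M$ with $400\,c_0/\sqrt M\leq0.01$. If $\tau=M+1$, the left side would be at least $tM/32$. This is impossible, as $c_0\sqrt M\leq M/64$ and $tM/64\geq6.25\,T$. So $\tau\leq M$, and
\begin{equation}\label{cost}
t\sum_{0\leq l<\tau}k_l\leq5.15\,T+c\log Q.
\end{equation}

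\medskip
\emph{Step 5: conclusion.}
Let $u$ be a live cell of level $l$. The reduction of $Y_u$ modulo a prime $p$ has dimension $k_l$ and degree at most $D$. So it has at most $(g+1)Dp^{k_l}$ points over $\mathbb F_p$. Hence $u$ contains at most $cD^2e^{tk_l}$ cells of level $l+1$. There are at most $D$ cells of level $0$. By \eqref{cost}, there are at most $Q^ce^{5.15\,T}$ live cells of level $\tau$, and they cover $B$. Take for $U$ the largest of them, and $Y=Y_U$. This proves (i), and (ii) holds because $U$ is diffuse.
\end{proof}

\section{Regulators of simple abelian varieties}\label{simple}

In this section $A$ is simple over $\Q$, of dimension $g$ and rank $r\geq1$. We fix a polarization $\varphi$, and write $\hh=\hh_\varphi$ and $Q_0=r\,h_A\deg\varphi$.

\subsection{Weil height and canonical height}
To apply Theorem \ref{cover} without losing a power of $e^{h_A}$, we use a stretched embedding. This device is familiar from transcendence theory.

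\begin{lemma}\label{embed}
Suppose that $A(\Q)$ contains a point $P$ of infinite order with $\hh(P)\leq r$. Then there is an embedding $\iota:A\to\PP^N$ over $\Q$, with $N\leq c$ and degree $\Delta=g!\,\lambda^g\leq Q_0^c$, such that $h(\iota(x))\leq\lambda(\hh(x)+1)$ for all $x\in A(\Q)$.
\end{lemma}

\begin{proof}
Zarhin's trick \cite[Section 16]{Mil86} gives a quotient $A'$ of $A^8$ by a subgroup of order $(\deg\varphi)^4$, with a principal polarization $\mu$ over $\Q$. The first factor $A$ embeds in $A'$, and $\mu$ induces $\varphi$ on it. We have $h_{A'}\leq Q_0^c$. Let $\mathcal M$ be the canonical symmetric line bundle over $\Q$ inducing $2\mu$. Over $\Qb$ we have $\mathcal M^8\simeq L_0^{16}$, for a symmetric $L_0$ inducing $\mu$. Put $L=\mathcal M^8|_A$, so that $\hh_L=16\lambda_\varphi\hh$.

The restrictions to $A$ of the sections of $\mathcal M^8$ form a linear system defined over $\Q$. Extract a basis of it from the theta functions. By Theorem \ref{theta}, we get an embedding $\psi_0:A\to\PP^{N_0}$ over $\Qb$, with $N_0\leq c$ and $h\circ\psi_0\leq\hh_L+Q_0^c$. Its image lies in no hyperplane, and it is projectively equivalent to an embedding defined over $\Q$.

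Since $A$ is simple, the multiples of $P$ are Zariski dense. So they are distinct modulo any proper algebraic subgroup of $A_{\Qb}$. By Philippon's zero lemma \cite{Phi}, a non-zero section of $L^b$ cannot vanish at $jP$ for all $0\leq j\leq c\,b^g(L^g)$. Avoiding a bounded union of hyperplanes at each step, we find $N_0+2$ points $jP$, with $j\leq Q_0^c$, whose images under $\psi_0$ form a projective frame.

Let $\gamma$ be the projective transformation sending this frame to the standard one. It has height at most $Q_0^c$. The embedding $\psi=\gamma\psi_0$ is defined over $\Q$. Indeed, it differs from a rational embedding by a transformation sending one rational frame to another. Moreover $h\circ\psi\leq\hh_L+C_0$, with $1\leq C_0\leq Q_0^c$.

Finally, take $m=\lceil\sqrt{C_0}\rceil$, and let $\iota(x)$ be the Segre image of $(\psi(x),\psi(mx))$. Then $\iota^*\mathcal O(1)\simeq L^{1+m^2}$, so $\lambda=16(1+m^2)\lambda_\varphi\geq2C_0$. We get $h(\iota(x))\leq\lambda\hh(x)+2C_0$, as required.
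\end{proof}

\subsection{Sums of points}

\begin{lemma}\label{sidon}
Let $A\subset\PP^N$, $Y$, $U$ and $D$ be as in Theorem \ref{cover}. Suppose that $\hh\leq T_0$ on $U$, with $T_0>0$. Then for every $\beta>0$,
$$(\Card U)^{32}\leq c\,(\Delta D)^c\,32^{r/2}\,e^{1.05\,\beta T_0}\,\theta(\beta).$$
\end{lemma}

\begin{proof}
We may assume $k=\dim Y\geq1$. As $32k\leq g$, Lemma \ref{kneser} shows that the sum map $\sigma:Y^{32}\to A$ is generically finite onto its image. So its differential is injective at some smooth point $(y_1,\dots,y_{32})$.

For each $i$, choose $g-k$ forms $F_{i,j}$ of degree $D$, vanishing on $Y$, whose differentials cut out $T_{y_i}Y$ in $\Lie A$. For an invariant vector field $\partial$, the derivative $\partial F_{i,j}$ is a well-defined section of $\mathcal O_Y(D)$. For $x\in Y^{32}$, consider the linear map
$$(\partial_1,\dots,\partial_{32})\longmapsto\big(\partial_iF_{i,j}(x_i)\big)_{i,j}$$
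on the subspace of $(\Lie A)^{32}$ where $\sum\partial_i=0$. It is injective for $x=(y_i)$. So one of its maximal minors is a non-zero section $s$ of $\mathcal O(d_1,\dots,d_{32})$ on $Y^{32}$, with all $d_i\leq gD$. If $s(x)\neq0$, then $x$ is an isolated point of its fibre under $\sigma$. A fibre is the intersection of $Y^{32}$ with a translate of $\{\sum x_i=0\}\subset A^{32}$. By B\'ezout's inequality it has at most $c(\Delta D)^c$ isolated points.

Choose $x$ uniformly in $U^{32}$. Applying Theorem \ref{cover}(ii) to one coordinate at a time gives $\Prob(s(x)=0)\leq32/1000$. Let $z$ be the barycentre of $U$ in $A(\Q)\otimes\R$. The mean of $\hh(\sigma(x)-32z)$ is at most $32T_0$. So this quantity is at most $32\cdot1.05\,T_0$ with probability at least $1/21$. Thus at least one tuple in a hundred satisfies both this bound and $s(x)\neq0$. Lemma \ref{poisson}(b) bounds the number of possible sums, and the result follows.
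\end{proof}

\begin{proof}[Proof of Theorem \ref{thetabound}]
Let $\beta=5.33$. If every rational point with $\hh\leq r$ is a torsion point, then $\theta(\beta)\leq2\Card A(\Q)_\tors$ by Lemma \ref{poisson}(c), and we are done. Otherwise, embed $A$ by Lemma \ref{embed}. Split the range $0\leq\hh\leq r$ into unit intervals. Lemma \ref{poisson}(c) then gives an integer $T_0\in[1,r]$ such that $S=\{P\in A(\Q):\hh(P)\leq T_0\}$ satisfies
$$\Card S\geq\frac{e^{\beta(T_0-1)}\,\theta(\beta)}{2r}.$$
Apply Theorem \ref{cover} with $T=T_0+1$, and then Lemma \ref{sidon}. We obtain
$$\log\theta(\beta)+\beta T_0\leq5.15\,T_0+\frac1{32}\Big(\frac r2\log32+1.05\,\beta T_0+\log\theta(\beta)\Big)+c\log Q_0.$$
Since $\beta(1-1.05/32)>5.15$, the terms in $T_0$ may be dropped. What remains is
$$\log\theta(\beta)\leq\frac r{62}\log32+c\log Q_0.$$
This proves Theorem \ref{thetabound}, and with it Theorem \ref{main}.
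\end{proof}

\section{Questions}\label{questions}

\subsection{Growth with the rank}
We have not tried to optimize the constant $21/20$.

\begin{ques}
Does Theorem \ref{main} hold with $21/20$ replaced by any given constant, if $C$ may depend on that constant?
\end{ques}

\subsection{Growth with the degree}
Weil restriction hides the dependence of $C$ on $d$. A closer analogue of Zimmert's theorem would also apply to a fixed abelian variety over a tower of number fields.

\begin{ques}
Is there an absolute constant $a>1$ such that $\Reg(A/K)\geq a^r(d\,h_A)^{-C}$, with $C$ depending only on $g$?
\end{ques}

\subsection{Sharper degree bounds}
For a curve generating a principally polarized abelian variety, the factor $w(1/g)$ of Proposition \ref{volume} can be replaced by $g$.

\begin{ques}
For geometrically simple $A$, can $w(k/g)$ be replaced by $g/k$ for all $k$?
\end{ques}

\end{document}
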